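\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\area}{\mathcal H^{d-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}{\bf\Large Large Deviations in Quantum Lattice Systems:\\[2pt]
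Phase Coexistence and the Wulff Construction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a surface-order large deviation principle for the coexisting low
temperature phases of quantum spins or interacting lattice fermions, in every
dimension $d\ge2$. It holds for small finite-range quantum perturbations of a
classical interaction, with no symmetry or sign condition, and for all
macroscopic observables. The rate function is given by a surface tension and,
for two phases, by the Wulff construction.
\end{abstract}

\section{Introduction and statement of the results}

Large deviation theory connects the fluctuations of macroscopic observables
with thermodynamics. For quantum systems it has been developed mostly where the
equilibrium state is unique. The density of quantum gases was studied in
\cite{LLS,GLM}, and one-site observables at high temperature in \cite{NR}.
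Lenci and Rey-Bellet \cite{LR} proved upper bounds for general observables, at
high temperature and in dimension one. Dimension one was completed in
\cite{HMO,Og}, and further results are in \cite{OR,DMNS}. A common starting
point is to compare the infinite-volume state with a finite-volume Gibbs state,
up to a factor $e^{o(|\Lambda|)}$. It is now known that this comparison can
fail in dimension two \cite{Pe,We}.

This paper concerns the region where several phases coexist. There a
macroscopic observable can take any value between its means in the pure phases
at no volume-order cost, because it is enough to create a droplet of one phase
inside another. Thermodynamics predicts that the probability of such a value is
governed by the surface free energy of the best droplet, whose shape is given
by the Wulff construction. For classical ferromagnets this is a theorem
\cite{DKS,Bo,CP}; see \cite{BIV} for a review. The proofs condition on spin
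configurations and, for $d\ge3$, use correlation inequalities. These tools are
missing for general quantum systems, and for fermions in particular, since the
weights of the imaginary-time representation are not positive. Quantum
Pirogov--Sinai theory \cite{BKU,DFF,BK} constructs the pure phases, and rigid
interfaces parallel to a lattice plane are treated in \cite{BCF}. A droplet,
however, has interfaces of all orientations. We know of no earlier derivation
of the Wulff construction for systems with a sign problem.

We describe the results on an example; the general statements are in
Section~\ref{main-sec}. Consider spin-$1/2$ fermions on $\bZ^d$, $d\ge2$, with
the extended Hubbard Hamiltonian
\begin{equation}\label{hub}
H=-\sum_{x,y,s}T_{x-y}\,c^*_{x,s}c_{y,s}
+U_0\sum_x n_{x,\uparrow}n_{x,\downarrow}
-J_0\sum_{\langle x,y\rangle}n_xn_y-\mu\sum_xn_x .
\end{equation}
The hopping matrix is Hermitian and connects sites of a common unit cube. We
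take $J_0>0$ and $U_0<2dJ_0$. For $T=0$ and $\mu=U_0/2-2dJ_0$, the ground
states are the empty and the full lattice. For small hopping and large inverse
temperature $\beta$ there is a nearby value of $\mu$ at which a dilute phase
$\omega_-$ coexists with a dense phase $\omega_+$ \cite{DFF,BK}. No relation
between $\beta$ and the hopping is required, so $\beta|T_{x-y}|$ may be
arbitrarily large.

For a local self-adjoint observable $A$, let $K_L$ be the sum of its translates
over a cube of side $L$, and let $k_\pm=\omega_\pm(A)$. A family of probability
measures $\mathbf P_L$ satisfies the \emph{surface-order large deviation
principle} with the lower semicontinuous rate function $I$ if
\begin{equation}
\limsup_{L\to\infty}\frac{\log\mathbf P_L(C)}{L^{d-1}}\le-\inf_CI,\qquad
\liminf_{L\to\infty}\frac{\log\mathbf P_L(O)}{L^{d-1}}\ge-\inf_OI
\end{equation}
for all closed $C$ and open $O$.

\medskip\noindent
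{\bf General observables.} There is a surface tension $\tau$ such that, for
every $A$, the distribution of $L^{-d}K_L$ in the state $\omega_-$ satisfies
this principle with
\begin{equation}
I(x)=\inf\Big\{\int_{\partial^*\Omega}\tau(n)\,d\area\ :\
k_-+(k_+-k_-)\,|\Omega\cap[0,1]^d|=x\Big\}.
\end{equation}
The infimum is over sets of finite volume and perimeter. The observable need
not commute with the energy or with the occupation numbers; it may be the
kinetic energy, for instance. It enters only through the two numbers $k_\pm$.

\medskip\noindent
{\bf Droplet shape.} Let $\cW=\{y:y\cdot n\le\tau(n)\text{ for all unit }n\}$
be the Wulff crystal. If $k_+>k_-$ and $s>0$ is not too large, then
\begin{equation}
\lim_{L\to\infty}\frac1{L^{d-1}}\log\omega_-
\big(L^{-d}K_L\ge k_-+s(k_+-k_-)\big)=-d\,|\cW|^{1/d}s^{(d-1)/d}.
\end{equation}
If $K_L$ is the particle number, then, conditionally on this event, the excess
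particles form a single macroscopic droplet of shape $\cW$.

\medskip
The theorem covers any number of coexisting phases. It is limited to low
temperature, to small finite-range perturbations, and to points of the phase
diagram where all the classical ground states survive. For two ground states
this is the whole coexistence manifold of Pirogov--Sinai theory. We do not
claim a large deviation principle at volume order.

The proof never expands around an interface. We first prove a Peierls
inequality for free energies, by measuring contours and erasing them. We then
show that the system can be cut along a surface lying in a pure phase, at a
cost that does not depend on the rest of the system. Here the lack of
positivity is overcome by H\"older's inequality in imaginary time. Cutting and
gluing give the surface tension by subadditivity. Finally, below volume order,
probabilities are determined by free energies even for non-commuting
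observables.

Several ideas come from earlier work. The space-time blocks follow
\cite{BKU,DFF}, and the factorization of fermionic signs follows
\cite{DFF,BK}. Exchanging two copies of a system inside a cluster is used in
\cite{vdBM} and, at high temperature and together with the resummation of
\cite{Ha}, in \cite{KGKRE}. We use the $L^1$ description of phase profiles of
\cite{Bo,CP,BIV}, cell problems as in \cite{BFM}, and the link between large
deviations and $\Gamma$-convergence of relative entropies \cite{Ma}.

\section{Quantum lattice systems}

General references are \cite{BR} for spins and \cite{AM} for fermions.
Throughout, $d\ge2$.

\subsection{Observable algebras}

Each site carries a Hilbert space with a finite orthonormal basis $\cS$. For
fermions, $\cS$ is the set of occupation patterns of a site. The algebra of a
finite set $X$ is generated by matrix units $e_x(s,s')$, $x\in X$. A fermionic
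unit is odd if it changes the particle number by an odd amount, and all other
units are even. Units at different sites anticommute if both are odd and
commute otherwise. The even part of this algebra is $\cO_X$, and $\upsilon_x$
is the translation by $x$. All states are even, so states on disjoint sets have
a product. Diagonal operators are functions of the configuration
$\sigma\in\cS^{\bZ^d}$, and every state induces a probability law for $\sigma$.

Distances in $\bZ^d$ are in the supremum norm, $B_r(x)$ is a ball, and points
at distance one are adjacent. The \emph{plaquette} $x$ is the set of sites
$\Box_x=x+\{0,1\}^d$. Two distinct plaquettes are adjacent exactly when they
share a site. For a set of sites $D$, $\partial D$ is the set of plaquettes
meeting both $D$ and $D^c$. A finite set $D$ is \emph{simple} if $D^c$ is
connected.

\subsection{Interactions and macroscopic observables}

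Fix $Q\subset\cS$ with at least two elements. A plaquette has \emph{label}
$b\in Q$ if $\sigma\equiv b$ on it, and is \emph{excited} if it has no label.
We write $\cN_X$ for the number of excited plaquettes in a set $X$. The
interaction consists of the translates $\Phi_x,V_x$ of two self-adjoint
elements of $\cO_{\Box_0}$, with $\Phi_x$ diagonal. Periodic finite-range
interactions and periodic ground states are brought to this form by grouping
sites into cubes.

For a finite set $D$ and a label field $v\in Q^{\bZ^d}$ put
\begin{equation}
H^v_D=\sum_{\Box_x\cap D\ne\emptyset}\Phi_x+\sum_{\Box_x\subset D}V_x ,
\end{equation}
with $\sigma=v$ outside $D$. For $v\equiv a$ we write $H^a_D$. To \emph{freeze}
a site means to fix its value and drop the terms $V_x$ whose plaquette contains
it.

The macroscopic observable of a local self-adjoint $A$ is
$K_L=\sum_{x\in\{0,\dots,L-1\}^d}\upsilon_xA$. Omitting the terms that stick
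out of the cube changes nothing below.

\subsection{Gibbs-KMS states}

For a finite-volume Hamiltonian let $Z(H)=\tr e^{-\beta H}$ and
$\rho_H=e^{-\beta H}/Z(H)$, and abbreviate $\rho^a_D=\rho_{H^a_D}$. The free
energy $F_H(\nu)=\beta\nu(H)-S(\nu)$ and the relative entropy are related by
\begin{equation}\label{var}
F_H(\nu)+\log Z(H)=S(\nu|\rho_H)\ge0 .
\end{equation}
In particular, for $U\ge0$,
\begin{equation}\label{bog}
S(\rho_H|\rho_{H+U})+\log\frac{Z(H)}{Z(H+U)}=\beta\rho_H(U),
\end{equation}
and both terms on the left are nonnegative. By monotonicity of the relative
entropy, for a projection $P$ and a self-adjoint $T$,
\begin{equation}\label{mono}
-\nu(P)\log\rho(P)\le S(\nu|\rho)+\log2,\qquad
\nu(T)\le S(\nu|\rho)+\log\rho(e^T).
\end{equation}
For self-adjoint $H,H'$ and arbitrary $G$, the Trotter formula and H\"older's
inequality give, in Schatten norms,
\begin{equation}\label{trot}
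\|e^{H+iH'+G}\|_n\le e^{\|G\|}\,\|e^H\|_n .
\end{equation}

Let $p=\lim|\Lambda|^{-1}\log Z(H^a_\Lambda)$ be the pressure; limits are taken
along cubes. An \emph{equilibrium state} is a translation invariant state
$\varphi$ with $s(\varphi)-\beta\varphi(\Phi_0+V_0)=p$, where $s$ is the mean
entropy. Equivalently, it is a translation invariant KMS state. We use three
standard facts.
\begin{itemize}
\item Every equilibrium state is a mixture of ergodic equilibrium states.
\item If $-\beta H$ is perturbed by $\alpha\sum_x\upsilon_xA$, the right
derivative of the pressure at $\alpha=0$ is the maximum of $\varphi(A)$ over
the equilibrium states.
\item $S(\varphi|_D)\ge s(\varphi)|D|$ for every finite $D$, by strong
subadditivity.
\end{itemize}

\section{Surface-order large deviations}\label{main-sec}

We make the following assumptions, in which $\delta$ is small.
\begin{itemize}
\item[\bf H1:] {\bf Low temperature.} $\Phi_x=0$ if the plaquette $x$ has a
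label, and $1\le\Phi_x\le\bar\Phi$ if it is excited. Moreover
$\|V_x\|\le\delta$ and $\beta\ge1/\delta$.
\item[\bf H2:] {\bf Coexistence.} For each $a\in Q$ there is an equilibrium
state $\varphi_a$ with $\varphi_a(\sigma_0\ne a)\le\delta$.
\end{itemize}

\begin{remark}
Suppose that $V$ contains $|Q|-1$ external fields which completely lift the
degeneracy of the ground states. For small perturbations and low temperatures,
quantum Pirogov--Sinai theory \cite{BKU,DFF,BK} provides a small value of the
fields at which {\bf H2} holds. The proofs below use only {\bf H1} and
{\bf H2}. For \eqref{hub}, put $s_x=n_x-1$. At $\mu=U_0/2-2dJ_0$ the classical
energy of a bond is $-J_0s_xs_y+U_0(s_x^2+s_y^2)/4d$, which is minimal exactly
when $s_x=s_y=\pm1$. So {\bf H1} holds after a shift and a rescaling of the
energy.
\end{remark}

Let $\cP_a$ be the set of maps $u:\bR^d\to Q$ whose level sets have finite
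perimeter and which satisfy $|\{u\ne a\}|<\infty$. At $\area$-almost every
point of its jump set $J_u$, such a map has two values $u^\pm$ and a normal
$n_u$ pointing from $u^-$ to $u^+$ \cite{AFP}. Given functions $\tau_{bc}$ on
the unit sphere with $\tau_{bc}(n)=\tau_{cb}(-n)$, put
\begin{equation}
W(u;\Delta)=\int_{J_u\cap\Delta}\tau_{u^-u^+}(n_u)\,d\area,\qquad
W(u)=W(u;\bR^d).
\end{equation}

By item 1 of the theorem below, the matrix $\omega_a(\sigma_0=b)$ is diagonally
dominant. We may therefore fix functions $\chi^b$ on $\cS$ with
$\omega_a(\chi^b(\sigma_0))=\delta_{ab}$. The \emph{phase profile} is
\[
m_L(y)=\big(\chi^b(\sigma_{\lfloor Ly\rfloor})\big)_{b\in Q},\qquad y\in\bR^d .
\]
It belongs to a large closed ball $\cX$ of $L^\infty(\bR^d;\bR^Q)$, which is
compact and metrizable in the weak-$*$ topology. We identify $u\in\cP_a$ with
$(\one_{\{u=b\}})_b\in\cX$.

\begin{theorem}\label{main}
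There is $\delta_0>0$, depending only on $d,|\cS|,\bar\Phi$, such that
{\bf H1} and {\bf H2} with $\delta\le\delta_0$ imply the following.
\begin{enumerate}
\item {\bf(Pure phases)} The limits $\omega_a=\lim\rho^a_\Lambda$, $a\in Q$,
exist and satisfy $\omega_a(\sigma_0=a)>3/4$. They are exactly the ergodic
equilibrium states.
\item {\bf(Profiles)} There are continuous functions $\tau_{bc}$ such that, for
every $a$, the law of $m_L$ in $\omega_a$ satisfies the surface-order large
deviation principle. The rate function is $W$ on $\cP_a$ and $+\infty$
elsewhere. Moreover $W(u)\ge c\,\area(J_u)$ with $c>0$.
\item {\bf(Observables)} For every local self-adjoint $A$, the distribution of
$L^{-d}K_L$ in $\omega_a$ satisfies the surface-order large deviation principle
with
\begin{equation}
I(x)=\inf\Big\{W(u):u\in\cP_a,\ \int_{[0,1]^d}\omega_{u(y)}(A)\,dy=x\Big\}.
\end{equation}
\end{enumerate}
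\end{theorem}

\begin{remark}
The function $I$ is finite exactly on the convex hull of the numbers
$\omega_b(A)$, and vanishes only at $\omega_a(A)$. By Varadhan's lemma,
\[
\lim_{L\to\infty}L^{1-d}\log\omega_a(e^{\alpha K_L/L})=\sup_x(\alpha x-I(x)).
\]
On this scale the moment generating function of \cite{LR} thus has a
thermodynamic meaning for all observables. Item 1 is a quantum version of the
completeness theorem of \cite{Za}.
\end{remark}

\begin{corollary}
Let $Q=\{a,b\}$ and $k_a=\omega_a(A)<k_b=\omega_b(A)$. The Wulff crystal $\cW$
of $\tau=\tau_{ba}$ has nonempty interior. Let $s_0$ be the largest volume of a
dilate of $\cW$ that fits in the unit cube, and let $0<s<s_0$. Then
\[
\lim_{L\to\infty}L^{1-d}\log\omega_a\big(L^{-d}K_L\ge k_a+s(k_b-k_a)\big)
=-d\,|\cW|^{1/d}s^{(d-1)/d}.
\]
If $A$ is diagonal then, conditionally on this event, $m_L$ concentrates on the
profiles for which $\{u=b\}$ is a translated dilate of $\cW$, of volume $s$,
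contained in $[0,1]^d$.
\end{corollary}

\begin{proof}
Being a rate function, $W$ is lower semicontinuous. Replacing a face of a
polyhedron by a fine zigzag shows that the homogeneous extension of $\tau$ is
convex. The lower bound on $W$, applied to thin plates, gives
$\tau(n)+\tau(-n)\ge2c$. Hence $\tau$ is the support function of a convex body
$\cW$. Translating $\cW$ adds a linear function to $\tau$ and does not change
$W$, so we may assume $\tau>0$. The Wulff inequality \cite{FM} states that
$\int_{\partial^*\Omega}\tau\ge d|\cW|^{1/d}|\Omega|^{(d-1)/d}$, with equality
exactly for the translated dilates of $\cW$. Item 3 now gives the limit.

If $A$ is diagonal, Lemma~\ref{loceq} below shows that $L^{-d}K_L$ is
arbitrarily close to $\int_{[0,1]^d}(k_am_L^a+k_bm_L^b)$, outside an event
whose probability is exponentially small in $L^d$. The last statement follows
from item 2 and the equality case.
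\end{proof}

The proof of Theorem~\ref{main} occupies the rest of the paper. In
Sections~\ref{sec-p} and \ref{sec-s}, constants $C$ depend only on
$d,|\cS|,\bar\Phi$. Afterwards they may depend on $\beta$ as well. A large
integer $\ell$ will appear, and $C$ never depends on it. Constants that may
depend on $\ell$ are written $C_\ell$, and $\eps_\ell$ denotes quantities that
tend to zero as $\ell\to\infty$.

\subsection{A variational Peierls argument}\label{sec-p}

\begin{lemma}\label{surf}
For all $a\in Q$ and finite sets $E\subset D$,
\begin{gather}
\log Z(H^a_D)\ge\log Z(H^a_{D\setminus E})-C\delta\beta|E|,\label{frz}\\
\big|\log Z(H^a_D)-p|D|\big|\le C\delta\beta|\partial D|.\label{stab}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{frz} use in \eqref{var} the state $\rho^a_{D\setminus E}$, with
$\sigma=a$ on $E$. For the lower bound in \eqref{stab} use $\varphi_a|_D$. Its
entropy is at least $s(\varphi_a)|D|$, and by {\bf H2} its energy is at most
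$\varphi_a(\Phi_0+V_0)|D|+C\delta|\partial D|$.

For the upper bound let $D^+$ be the union of the plaquettes meeting $D$. Place
$n$ disjoint translates of $D^+$ in a cube $\Lambda$, with $n$ of order
$|\Lambda|$, and call the rest $\Lambda_0$. By \eqref{frz},
\[
\log Z(H^a_\Lambda)\ge n\log Z(H^a_D)+\log Z(H^a_{\Lambda_0})
-Cn\delta\beta|\partial D| .
\]
Insert the lower bound for $\Lambda_0$, use $|p|\le C\delta\beta$, divide by
$n$, and let $\Lambda$ grow.
\end{proof}

The next lemma is known; the argument is that of \cite{Ti}.

\begin{lemma}\label{conn}
Let $\gamma$ be a finite connected subset of $\bZ^d$, or of $\bZ^d\times\bZ_M$
with $M\ge4$. In each component of $\gamma^c$, the points adjacent to $\gamma$
form a connected set.
\end{lemma}

\begin{proof}
Suppose that they split into two non-adjacent parts, and mark the edges from
$\gamma$ to the first part. Some cycle contains exactly one marked edge. But
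every triangle contains an even number of them. The triangles generate all
cycles modulo 2, if in the periodic case we add one loop around $\bZ_M$ far
from $\gamma$. This is a contradiction.
\end{proof}

A \emph{contour} $\gamma$ is a component of the set of excited plaquettes. If
it is finite, its \emph{holes} $O$ are the finite components of $\gamma^c$, and
its \emph{hull} $\bar\gamma$ is the union of $\gamma$ and its holes. Its
\emph{exterior boundary} consists of the plaquettes outside $\bar\gamma$ that
are adjacent to $\gamma$. Let $\gamma^+$ be $\gamma$ together with all adjacent
plaquettes. By Lemma~\ref{conn}, the exterior boundary has a single label
$b_\gamma$, and $O\cap\gamma^+$ has a single label $b_O$. Two hulls are either
nested, or disjoint and non-adjacent. For a set $P$ of plaquettes, let $[P]$ be
the set of sites all of whose plaquettes are in $P$. Sites at distance at most
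2 belong to equal or adjacent plaquettes. Therefore
\begin{equation}\label{ring}
0<\dist(z,[\bar\gamma])\le2\ \Longrightarrow\
z\text{ belongs to an exterior boundary plaquette of }\gamma .
\end{equation}

We now introduce a penalty which is almost never paid in the phase $a$ and
which excludes the other phases. An \emph{$a$-droplet} is a component of
$\{y:\sigma_y\ne a\}$, where sites at distance at most 2 are regarded as
linked. Let $\pi^a_y$ be the indicator that $y$ belongs to an $a$-droplet of
diameter greater than $\ell$. It depends only on the sites of $B_{\ell+2}(y)$,
and it does not increase when sites are set to $a$. Put
\[
w=\ell^{3d},\qquad U^a_y=w\,\pi^a_y .
\]
A Hamiltonian $\hat H$ on a finite set $D$ is \emph{$a$-regular at $x_0$} if
\begin{equation}
\hat H=H^a_D+\sum_{y\in D}U^a_y+G,\qquad
G=G^*\in\cO_{D\setminus B_w(x_0)},
\end{equation}
and every component of $D^c$ that meets $B_w(x_0)$ has diameter greater than
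$2\ell$. The operator $G$ is arbitrary. It may, for instance, cancel the
distant penalties and force interfaces. We write $\hat H^y$ for $\hat H$ with
the site $y$ frozen to $a$.

Setting the site $y$ to $a$ in a given state removes $U^a_y$ and increases no
other penalty. It raises the rest of the free energy by at most $C\beta$. Hence
\eqref{var} gives, for $y\in D\cap B_{w/2}(x_0)$,
\begin{equation}\label{onesite}
Z(\hat H-U^a_y)\le e^{C\beta}Z(\hat H),\qquad
|\log Z(\hat H)-\log Z(\hat H^y)|\le C\beta .
\end{equation}

\begin{prop}\label{static}
For a finite set $X$ of plaquettes,
\begin{equation}\label{st}
Z(\hat H-\tfrac12\cN_X)\le e^{C\delta\beta|X|}Z(\hat H)
\end{equation}
in each of the following cases:
\begin{itemize}
\item[\rm(i)] $\hat H=H^a_D$ with $D$ simple;
\item[\rm(ii)] $\hat H$ is $a$-regular at $x_0$, $X\subset B_{w/2}(x_0)$, and
$\ell$ is large.
\end{itemize}
\end{prop}

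\begin{proof}
Let $H'=\hat H-\frac12\cN_X$. By \eqref{var} it suffices to show that
$F_{H'}(\nu)\ge-\log Z(\hat H)-C\delta\beta|X|$ for every state $\nu$. We first
prove (i), for all labels $a$ and with a constant $C_0$, by induction on $|D|$.

\emph{Measurement.} Let $\Gamma(\sigma)$ be the family of contours that meet
$X$ and are not in a hole of another contour meeting $X$, together with the
values of $\sigma$ on them. Let $|\Gamma|=\sum_{\gamma\in\Gamma}|\gamma|$, and
let $X_\Gamma$ be the part of $X$ outside their hulls. The projection
$P_\Gamma$ onto $\{\Gamma(\sigma)=\Gamma\}$ depends only on the sites of the
plaquettes in $X_\Gamma\cup\bigcup_{\gamma\in\Gamma}\gamma^+$. Let $\Pi_z$ be
the sum of the $P_\Gamma$ for which $\Box_z$ contains one of these sites. The
operator $V_z$ commutes with all the other $P_\Gamma$. So replacing $\nu$ by
$\sum P_\Gamma\nu P_\Gamma=\sum p_\Gamma\nu_\Gamma$ changes the expectation of
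$V_z$ by at most $2\delta\nu(\Pi_z)$.

Furthermore
$S(\nu)\le\sum p_\Gamma S(\nu_\Gamma)-\sum p_\Gamma\log p_\Gamma$. To encode
$\Gamma$, go through $X$ in a fixed order. At each $x$ that is not in a hull
already described, either declare that $x\in X_\Gamma$ or describe the member
of $\Gamma$ whose hull contains $x$. There are at most $C^n$ possible members
of size $n$. The code has length at most $C(|\Gamma|+|X_\Gamma|)$, and its mean
length bounds the Shannon entropy. Since $\delta\beta\ge1$, we get
\begin{equation}\label{meas}
F_{H'}(\nu)\ge\sum_\Gamma p_\Gamma
\big[F_{H'}(\nu_\Gamma)-C_0\delta\beta(|\Gamma|+|X_\Gamma|)\big].
\end{equation}
This defines $C_0$.

\emph{Erasure.} For $\gamma\in\Gamma$ and a hole $O$ of $\gamma$, put
$D_\gamma=D\cap[\bar\gamma]$ and $D_O=D\cap[O\setminus\gamma^+]$. Suppose that
a plaquette of $\bar\gamma$ contains a site of $D^c$. A path in $D^c$ leading
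far away from this site crosses the exterior boundary, so $b_\gamma=a$. In the
same way $b_O=a$ if a plaquette of $O\setminus\gamma^+$ contains a site of
$D^c$. Thus $D_\gamma$ has the constant boundary condition $b_\gamma$, and
$D_O$ has the constant boundary condition $b_O$. The set $D_O$ is simple and
smaller than $D$. If $b_O\ne b_\gamma$, no plaquette of $O\setminus\gamma^+$
meets $D^c$, so $|\partial D_O|\le C|O\cap\gamma^+|$. We apply \eqref{frz}, and
then \eqref{stab} to the holes with $b_O\ne b_\gamma$, and find
\begin{equation}\label{holes}
\log Z(H^{b_\gamma}_{D_\gamma})\ge\sum_O\log Z(H^{b_O}_{D_O})
-C\delta\beta|\gamma| .
\end{equation}

Let $\nu'_\Gamma$ be the restriction of $\nu_\Gamma$ to
$D\setminus\bigcup D_\gamma$, multiplied by the states
$\rho^{b_\gamma}_{D_\gamma}$. Let $F_{\rm out}$ be the free energy of this
restriction, computed with the terms of $\hat H$ that meet no $D_\gamma$. In
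$\nu_\Gamma$ the sites of $D_\gamma\setminus\bigcup D_O$ have fixed values, and
$\Phi_x-\frac12\ge\frac12$ on $\gamma$. Subadditivity of the entropy gives
\begin{align*}
F_{H'}(\nu_\Gamma)&\ge F_{\rm out}+\sum_\gamma
\Big[(\tfrac12-C\delta)\beta|\gamma|
-\sum_O\log Z(H^{b_O}_{D_O}-\tfrac12\cN_{X\cap O})\Big],\\
F_{\hat H}(\nu'_\Gamma)&\le F_{\rm out}+\sum_\gamma
\Big[C\delta\beta|\gamma|-\log Z(H^{b_\gamma}_{D_\gamma})\Big].
\end{align*}
The induction hypothesis and \eqref{holes} now imply
\[
F_{H'}(\nu_\Gamma)\ge-\log Z(\hat H)+(\tfrac12-C\delta)\beta|\Gamma|
-C_0\delta\beta(|X|-|X_\Gamma|).
\]
Together with \eqref{meas}, this proves (i) for small $\delta$.

\emph{Case {\rm(ii)}.} We first remove the large droplets from $X$. Let $Y$ be
the set of sites of $D$ that belong to plaquettes of $X$. Measure
$Y'=\{y\in Y:\pi^a_y=1\}$ and set the sites of $Y'$ to $a$. Call the resulting
state $\tilde\nu$, and put $n=\nu(|Y'|)$.

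The measurement affects at most $C\ell^d|X|$ terms $V_z$. Let $\Pi'_z$ be the
event that $Y'$ meets $B_{\ell+3}(z)$. The change in $V_z$ vanishes when
compressed to the range of $1-\Pi'_z$, so its expectation is at most
$4\delta\nu(\Pi'_z)^{1/2}\le2\delta(\ell^{-d}+\ell^d\nu(\Pi'_z))$. The sum over
$z$ is at most $C\delta|X|+C\ell^{2d}n$. The outcome has entropy at most
$|Y|\log2$. Resetting $Y'$ costs at most $C\beta n$ and saves at least
$\beta wn$ in penalties. Since $w\gg\ell^{2d}$,
\[
F_{H'}(\tilde\nu)\le F_{H'}(\nu)+C\delta\beta|X| .
\]

Now apply the measurement and the erasure to $\tilde\nu$. The sites with
$\sigma\ne a$ of a contour $\gamma\in\Gamma$ lie in one droplet $\Theta$, whose
diameter is now at most $\ell$. Hence $\gamma$ has diameter at most $\ell+1$,
and $[\bar\gamma]$ lies in the smallest box containing $\Theta$. So neither
operation affects $G$, and the components of $D^c$ are long enough for the path
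argument. In the holes we use (i).

It remains to check that erasure increases no penalty. If $b_\gamma=a$, then by
\eqref{ring} every new droplet meeting $D_\gamma$ is contained in it. If
$b_\gamma\ne a$, the exterior boundary sites of $\gamma$ belong to $\Theta$. By
\eqref{ring}, a new droplet meeting $D_\gamma$ is then contained in the union
of $\Theta$ and of the sets $D_{\gamma'}$ associated with the same $\Theta$. In
both cases it has diameter at most $\ell$. Every other new droplet is contained
in an old one.
\end{proof}

\subsection{Screening}\label{sec-s}

Let $\hat H$ be as in Proposition~\ref{static}. Expand
$\tr(Ae^{-\beta\hat H})$ in a Dyson series in the $V_y$ and $G$, and write
these operators and $A$ as sums of even monomials in the matrix units. The
result is an absolutely convergent integral over \emph{histories}. A history
consists of finitely many \emph{jumps}, which are monomials with times
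attached, including one of $A$ at time 0, and of a compatible $\beta$-periodic
trajectory of $\sigma$. Its weight is the product of the coefficients of the
jumps, a fermionic sign, and the exponential of minus the time integral of the
diagonal energy.

Divide the time circle into $M\ge4$ intervals of length
$t\in[\delta^{-1/2},2\delta^{-1/2}]$. A \emph{block} is a pair
$(x,k)\in\bZ^d\times\bZ_M$ of a plaquette and an interval. It is \emph{quiet}
if, during that interval, there is no jump of any $V_y$ with $|y-x|\le1$ and
$x$ has a label. Otherwise it is \emph{active}.

\begin{lemma}\label{weights}
Let $\|A\|\le1$ and let $\cA,\cB$ be disjoint finite sets of blocks, lying over
$B_{w/3}(x_0)$ in case {\rm(ii)}. Consider the histories in which the blocks of
$\cA$ are active and those of $\cB$ are quiet with prescribed labels. The
modulus of their total weight is at most
\[
\theta^{|\cA|}\,C^{|\cB|}\,Z(\hat H),
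\]
where $\theta\to0$ as $\delta\to0$. In case {\rm(ii)} the bound gains a factor
$e^{-w}$ if the labels force some $\pi^a_y$ to equal 1 during some interval. It
loses at most a factor $C^M$ if we also require that $\sigma_{x_0}=a$ and that
no jump involves $x_0$.
\end{lemma}

\begin{proof}
For each block in or adjacent to $\cA\cup\cB$, specify whether it contains a
jump. For each block of $\cA\cup\cB$ that is touched by no jump, specify the
configuration on its plaquette. This splits the set of histories into at most
$C^{|\cA|+|\cB|}$ classes.

Fix a class and an interval. Let $Y_1$ and $Y_0$ be the sets of plaquettes
where a jump is required and forbidden, respectively. Let $P$ be the projection
onto the specified configurations, and let $Y_2$ be the set of specified
plaquettes that are excited. At most $3^d|Y_1|+|Y_2|$ blocks of $\cA$ lie in
this interval. With $H_0=\hat H-\sum_{Y_0\cup Y_1}V_y$, summing the Dyson
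series over the interval gives the operator
\[
T=P\oint\prod_{y\in Y_1}\frac{dz_y}{2\pi i\,z_y(z_y-1)}\,
\exp\Big(-tH_0-t\sum_{y\in Y_1}z_yV_y\Big),\qquad|z_y|=\delta^{-1/2}.
\]
The projection $P$ commutes with every term of the exponent. By \eqref{trot},
\[
\|T\|_M\le(C\delta^{1/2})^{|Y_1|}\,\big(\tr Pe^{-\beta H_0}\big)^{1/M}.
\]
On the range of $P$ we have $\cN_{Y_2}=|Y_2|$. Hence, by \eqref{st},
\[
\tr Pe^{-\beta H_0}\le e^{-\beta|Y_2|/2}Z(H_0-\tfrac12\cN_{Y_2})
\le e^{-\beta|Y_2|/2+C\delta\beta(|Y_0|+|Y_1|+|Y_2|)}Z(\hat H).
\]
If $P$ forces $\pi^a_y=1$, then \eqref{onesite} bounds the same trace by
$e^{-\beta w+C\beta+\delta\beta(|Y_0|+|Y_1|)}Z(\hat H)$, and we take the
geometric mean of the two bounds.

The weight of the class is the trace of $A$ times the product of the $M$
operators $T$, so H\"older's inequality gives the claim. The condition at $x_0$
only enlarges each $Y_0$ by at most $2^d$ plaquettes and decreases $P$.
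\end{proof}

The next result says that the penalty shields the neighborhood of $x_0$ from an
arbitrary environment.

\begin{prop}\label{screen}
Let $\hat H_1,\hat H_2$ be $a$-regular at $x_0$, on domains that contain $x_0$
and agree in $B_w(x_0)$. Let $A$ be supported in $B_\ell(x_0)$, with
$\|A\|\le1$. If $\ell$ is large, depending on $\beta$, then
\[
|\rho_{\hat H_1}(A)-\rho_{\hat H_2}(A)|\le e^{-\ell},\qquad
\Big|\log\frac{Z(\hat H_1^{x_0})}{Z(\hat H_1)}
-\log\frac{Z(\hat H_2^{x_0})}{Z(\hat H_2)}\Big|\le e^{-\ell}.
\]
\end{prop}

\begin{proof}
Multiply the difference of the expectations by $Z(\hat H_1)Z(\hat H_2)$. We get
the weight of all pairs of histories with $A$ inserted in the first, minus the
weight of all pairs with $A$ inserted in the second.

Let $\Sigma$ be the set of all blocks over $B_{2\ell}(x_0)$. Among the blocks
over $B_{w/4}(x_0)$, consider those that are in $\Sigma$ or are active in one
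of the two histories. Let $\cC$ be the component of this set that contains
$\Sigma$, and let $\bar\cC$ be its hull in $\bZ^d\times\bZ_M$. Adjacent quiet
blocks outside $\Sigma$ have equal labels. So if $\cC$ does not reach the
boundary of $B_{w/4}(x_0)$, its exterior boundary has a single label in each
history, by Lemma~\ref{conn}. Call the pair \emph{good} if this is the case and
both labels are $a$.

\emph{Bad pairs.} There are at most $C^{n+|\Sigma|}$ sets $\cC$ with
$|\cC\setminus\Sigma|=n$. For each of them specify, in both histories, the
activity and the labels on $\cC\setminus\Sigma$ and on the neighbors of $\cC$
over the ball. By Lemma~\ref{weights}, these choices contribute at most
$\theta^nC^{n+|\Sigma|}Z(\hat H_1)Z(\hat H_2)$ in total.

If $\cC$ reaches the boundary, then $n\ge w/5$. Otherwise fix an interval, and
take the component of the section of $\bar\cC$ that contains $B_{2\ell}(x_0)$.
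Its exterior boundary in $\bZ^d$ is connected, has diameter greater than
$\ell$, and is part of the exterior boundary of $\cC$. A label different from
$a$ therefore forces some $\pi^a_y=1$. Since $|\Sigma|\le CM\ell^d$, the bad
pairs change the normalized expectations by at most
\begin{equation}\label{bad}
C^{M\ell^d}\Big(\sum_{n\ge w/5}(C\theta)^n+e^{-w}\sum_{n\ge0}(C\theta)^n\Big)
\le e^{-w/6}.
\end{equation}

\emph{Good pairs.} Call a site \emph{inner} during an interval if all the
blocks of that interval that contain it are in $\bar\cC$. By the argument for
\eqref{ring}, a non-inner site within distance 2 of an inner site has the value
$a$ in both histories. So does any site at a moment when it becomes or ceases
to be inner. A jump of $V_y$ makes the neighboring blocks active. Hence every
jump involves either only inner sites or only non-inner ones. The jump of $A$
is inner and those of $G$ are not.

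We may therefore exchange the inner trajectories and the inner jumps of the two
histories. This exchanges their activity patterns in $\bar\cC$ and preserves
them elsewhere. It preserves $\cC$, so it is an involution on good pairs, and
it moves $A$ from one history to the other. We claim that each weight is a
product of an inner and an outer factor, and that the inner factor is the same
function for both systems. The good pairs then cancel.

The claim is clear for the coefficients of the jumps and for the $\Phi_x$. It
holds for the penalty because no droplet contains both inner and non-inner
sites. The fermionic sign is the sign of the permutation of the odd units that
sorts them by site, keeping the time order at each site. The monomials are
even, so the inner ones can be moved to the left of the outer ones without a
sign. Sorting each group gives an inner sign and an outer sign. At each site
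the inner word and the outer word are both even, so they can be brought
together without a sign. It remains to interleave them in time order. The word
at a site consists of alternating inner and outer strings, separated by moments
at which the value is $a$. Every string starts and ends at $a$, and so is even,
except possibly the first and the last when these are of the same kind. Thus
all the strings of at least one kind are even, and interleaving produces no
sign.

This proves the first inequality. For the second, replace the insertion of $A$
by the condition at $x_0$ of Lemma~\ref{weights}. This is an inner condition,
and the histories that satisfy it have total weight $Z(\hat H_i^{x_0})$. The
two ratios therefore differ by at most $e^{-w/6}$, as in \eqref{bad}. They are
at least $e^{-C\beta}$ by \eqref{onesite}, so we can take logarithms.
\end{proof}

\subsection{The pure phases}

Let $D$ be simple. Apply Lemma~\ref{weights} with $A$ the indicator that all
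plaquettes of a set $Y$ are excited. It gives $\rho^a_D(A)\le\theta^{|Y|}$. Let
$T_n(Y)$ be the total size of the contours of diameter at least $n$ whose hull
meets $Y$. Summing over families of disjoint connected sets gives
$\rho^a_D(e^{T_n(Y)})\le\exp(|Y|e^{-n})$ for small $\theta$. By \eqref{mono},
every state $\nu$ satisfies
\begin{equation}\label{tight}
\nu(T_n(Y))\le S(\nu|\rho^a_D)+|Y|e^{-n}.
\end{equation}

Call a contour \emph{small} if its diameter is at most $\ell+1$. Define
$\sigma^\ell$ by setting $\sigma$ equal to $b_\gamma$ on $[\bar\gamma]$, for
each small contour that is not in a hole of another small one. Then
$\sigma^\ell_x$ is a local function of $\sigma$, and the contours of
$\sigma^\ell$ are the large contours of $\sigma$. Each erased set
$[\bar\gamma]$ has diameter at most $\ell$. So \eqref{ring} and \eqref{tight}
give
\begin{equation}\label{pi}
\pi^b_x\le\one(\sigma^\ell_x\ne b),\qquad
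\rho^a_D(\sigma^\ell_x\ne a)\le e^{-\ell}.
\end{equation}

Adding $\sum_{y\in B_{2w}(x)}U^a_y$ to $H^a_D$ produces a Hamiltonian that is
$a$-regular at $x$. The added term has expectation at most
$Cw^{d+1}e^{-\ell}$. Let $\hat H$ be any $a$-regular Hamiltonian at $x$ whose
domain agrees with $D$ in $B_w(x)$. By \eqref{bog}, Pinsker's inequality and
Proposition~\ref{screen}, for large $\ell$,
\begin{equation}\label{ref}
|\rho_{\hat H}(A)-\rho^a_D(A)|\le e^{-\ell/3},\qquad
\Big|\log\frac{Z(\hat H)}{Z(\hat H^x)}
-\log\frac{Z(H^a_D)}{Z(H^a_{D\setminus\{x\}})}\Big|\le e^{-\ell/3}.
\end{equation}
Here $A$ is supported in $B_\ell(x)$ with $\|A\|\le1$, and in the second
estimate $D\setminus\{x\}$ must be simple too.

\begin{proof}[Proof of item 1 of Theorem~\ref{main}]
By \eqref{ref}, $\rho^a_\Lambda(A)$ converges as the distance from the support
of $A$ to $\Lambda^c$ grows. The limit $\omega_a$ is therefore translation
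invariant, and $\omega_a(\sigma_0\ne a)\le\sum_{n\ge1}(C\theta)^n<1/4$.

Let $\varphi$ be an ergodic equilibrium state. Then
$S(\varphi|_\Lambda\,|\,\rho^a_\Lambda)=o(|\Lambda|)$. By \eqref{tight}, a
given plaquette belongs to a contour of diameter at least $n$ with
$\varphi$-probability at most $e^{-n}$. So, almost surely, all contours are
finite and each plaquette is in finitely many hulls. The plaquettes outside all
hulls form a connected set, by Lemma~\ref{conn}. By ergodicity its label is a
constant, which we call $a$. It follows that
$\varphi(\pi^a_0)\le C\ell^de^{-\ell}$.

For a local self-adjoint $A$ consider, on a cube $\Lambda$,
\[
H(\alpha)=H^a_\Lambda+\sum_yU^a_y+\alpha\sum_x\upsilon_xA .
\]
Let $x$ be far from $\Lambda^c$. Deleting the terms $\alpha\upsilon_yA$ that
meet $B_w(x)$ leaves an $a$-regular Hamiltonian. So, by \eqref{ref},
$\rho_{H(\alpha)}(\upsilon_xA)=\omega_a(A)+O(e^{-\ell/3}+|\alpha|w^d)$.
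Integrate this in $\alpha$ and use $Z(H(0))\le Z(H^a_\Lambda)$. Taking
$\varphi$ as a trial state for $H(\alpha)$ and letting $\Lambda$ grow, we find
\[
\alpha\omega_a(A)-C|\alpha|(e^{-\ell/3}+|\alpha|w^d)
\le w\,\varphi(\pi^a_0)+\alpha\varphi(A).
\]
Choose $\alpha=\pm w^{-d-1}$ and let $\ell\to\infty$. This gives
$\varphi=\omega_a$. Finally, by {\bf H2}, each $\omega_a$ must occur in the
ergodic decomposition of $\varphi_a$.
\end{proof}

We also need a local description of the free energy of a pure phase. Order
$\bZ^d$ lexicographically. For a simple set $D$ and $x\in D$ put
\[
g_a(x,D)=\log Z(H^a_{D\cap\{y\le x\}})-\log Z(H^a_{D\cap\{y<x\}}).
\]
Then $\sum_xg_a(x,D)=\log Z(H^a_D)$. Both sets in the definition are simple. By
\eqref{ref} there is $\kappa>0$ such that
\begin{equation}\label{g}
\begin{split}
|g_a(x,D)-g_a(x,D')|&\le Ce^{-r^\kappa}
\quad\text{if $D$ and $D'$ agree in $B_r(x)$},\\
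|g_a(x,D)-p|&\le Ce^{-\dist(x,D^c)^\kappa}.
\end{split}
\end{equation}
The bulk value in the second line is identified by summing over a large cube.

\subsection{Probabilities and relative entropy}

From now on $a$ is fixed. Choose cubes $\Lambda'_L$ so large that
$\rho_L=\rho^a_{\Lambda'_L}$ and $\omega_a$ differ by at most $e^{-L^d}$ in
norm on $B_{L^2}(0)$. We may then replace $\omega_a$ by $\rho_L$. Put
$H_L=H^a_{\Lambda'_L}$. For a local self-adjoint $A$ and a cube
$\Delta\subset\bR^d$, let $\bar A_L$ be the average of $\upsilon_xA$ over
$x\in L\Delta$. All statements in this section also hold along subsequences.
The first one is a substitute for conditioning.

\begin{lemma}\label{cond}
Let $P_L$ be projections with $\log\rho_L(P_L)=o(L^d)$, and put
$\nu_L=\rho_L^{1/2}P_L\rho_L^{1/2}/\rho_L(P_L)$. Then
$S(\nu_L|\rho_L)\le-\log\rho_L(P_L)$. If $P_L\le\one(\bar A_L\ge y)$, then
$\nu_L(\bar A_L\le y-\eta)\to0$ for every $\eta>0$.
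\end{lemma}

\begin{proof}
The first claim follows from $\nu_L\le\rho_L/\rho_L(P_L)$. Let $n$ be the
number of sites of $L\Delta$, and let $K=n\bar A_L$. The $j$-fold commutator of
$K$ with $H_L$ has norm at most $j!\,C^jn$. Hence, for small $\alpha>0$,
\[
e^{-\alpha K}H_Le^{\alpha K}=H_L-\alpha[K,H_L]+G,\qquad\|G\|\le C\alpha^2n .
\]
The commutator $[K,H_L]$ is anti-self-adjoint, so \eqref{trot} gives
$\|e^{-\alpha K}\rho_L^{1/2}e^{\alpha K}\|_2\le e^{C\alpha^2n}$. Therefore
\[
\rho_L(P_L)\,\nu_L(\bar A_L\le y-\eta)
\le e^{-\alpha\eta n}\tr\big(e^{-\alpha K}\rho_L^{1/2}e^{\alpha K}\rho_L^{1/2}\big)
\le e^{-(\alpha\eta-C\alpha^2)n}.
\]
It remains to take $\alpha$ small.
\end{proof}

\begin{lemma}\label{loceq}
If $y>\max_b\omega_b(A)$, then $\rho_L(\bar A_L\ge y)\le e^{-cL^d}$ for some
$c>0$ and all large $L$. Consequently $\nu_L(\bar A_L\ge y)\to0$ whenever
$S(\nu_L|\rho_L)=o(L^d)$.
\end{lemma}

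\begin{proof}
Otherwise Lemma~\ref{cond} gives, along a subsequence, states with
$S(\nu_L|\rho_L)=o(L^d)$ and $\liminf\nu_L(\bar A_L)\ge y$. By \eqref{var},
\[
\alpha\nu_L(K)\le S(\nu_L|\rho_L)+\log Z(H_L-\alpha K/\beta)-\log Z(H_L).
\]
Decoupling $L\Delta$ from its complement changes each logarithm by
$O(L^{d-1})$. So $\alpha y$ is at most the change in the pressure, for every
$\alpha>0$. By item 1, the right derivative of the pressure is
$\max_b\omega_b(A)$, a contradiction. The last claim follows from \eqref{mono}.
\end{proof}

On a compact metric space, the large deviation principle is equivalent to the
following local statement \cite[Theorems 4.1.11 and 4.1.18]{DZ}. For every
point $y$, the upper and lower limits of $-L^{1-d}\log\mathbf P_L$ of the ball
of radius $\eta$ around $y$ both tend to $I(y)$ as $\eta\to0$.

\begin{prop}\label{transfer}
Suppose that $\omega_b(A)=\omega_b(A')$ for all $b$. If one of $\bar A_L$ and
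$\bar A'_L$ satisfies the surface-order large deviation principle in $\rho_L$,
then so does the other, with the same rate function.
\end{prop}

\begin{proof}
If $S(\nu_L|\rho_L)=o(L^d)$, then $\nu_L((\bar A_L-\bar A'_L)^2)\to0$ by
Lemma~\ref{loceq}. Since $\|[\bar A_L,\bar A'_L]\|\to0$, the two averages have
asymptotically the same moments in $\nu_L$, and hence the same distributions.

Let $P_L=\one(|\bar A_L-y|\le\eta)$. Along any subsequence with
$\log\rho_L(P_L)=O(L^{d-1})$, the states of Lemma~\ref{cond} thus satisfy
$\nu_L(|\bar A'_L-y|\le2\eta)\to1$. By \eqref{mono},
\[
-\log\rho_L(|\bar A'_L-y|\le2\eta)\le-\log\rho_L(P_L)+o(L^{d-1}).
\]
The same holds with $A$ and $A'$ exchanged, so the local rates coincide.
\end{proof}

\subsection{Subadditivity and surface tension}

For a label field $v$ and a set of sites $E$, let $U(v,E)$ be the sum of the
$U_y^{v(y)}$ over all $y$ such that $\dist(y,E)\le2w$ and $v$ is constant on
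$B_{\ell+2}(y)$. The \emph{excess free energy} of a simple set $D$ is
\begin{equation}
\cE(D,v)=\psi(D,v)-\log Z\big(H^v_D+U(v,D^c)\big),\qquad
\psi(D,v)=\sum_{x\in D}g_{v(x)}(x,D).
\end{equation}
The term $\psi$ subtracts the free energies of the bulk and of the walls. The
excess is additive over parts of $D$ at mutual distance at least 3. If $v$ is
constant on the plaquettes meeting $D$, then \eqref{bog} and \eqref{pi} give
\begin{equation}\label{pure}
0\le\cE(D,v)\le\eps_\ell|\partial D| .
\end{equation}

\begin{lemma}\label{glue}
Let $D'\subset D$ be simple and $E=D\setminus D'$. Let $E^*$ be the set of
$x\in E$ such that $v$ is not constant on $B_{3w}(x)$. Then
\[
\big|\psi(D,v)-\log Z\big(H^v_D+U(v,D'^c)\big)-\cE(D',v)\big|
\le\eps_\ell|E|+C_\ell|E^*| .
\]
In particular $\cE(D,v)\le\cE(D',v)+\eps_\ell|E|+C_\ell|E^*|$.
\end{lemma}

\begin{proof}
Freeze the sites of $E$ to their values in $v$, one at a time, in an order that
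keeps the complement connected. A site of $E^*$ changes $\psi$ and $\log Z$ by
at most $C_\ell$. Consider another site $x$, let $b=v(x)$, and let $D_1$ be the
current domain. The current Hamiltonian is $b$-regular at $x$. By \eqref{ref},
$\log Z$ decreases by
\[
\log Z(H^b_{D_1})-\log Z(H^b_{D_1\setminus\{x\}})
=\psi(D_1,b)-\psi(D_1\setminus\{x\},b),
\]
up to $\eps_\ell$. Replacing $b$ by $v$ on the right affects only sites at
distance greater than $3w$ from $x$. By \eqref{g}, this costs another
$\eps_\ell$. The last claim holds because $U(v,D'^c)\ge U(v,D^c)$.
\end{proof}

A profile $u:\bR^d\to Q$ is \emph{polyhedral} if its level sets are finite
unions of convex polyhedra. It is \emph{flat} if it is constant on each side of
a hyperplane; constants are included. It is \emph{transversal} to a cube
$\Delta$ if $\area(J_u\cap\partial\Delta)=0$. We denote by $u_L$ any label
fields that equal $u(x/L)$ except within a bounded distance of $LJ_u$.
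Similarly $\Delta_L$ denotes any lattice cubes whose faces are within a bounded
distance of those of $L\Delta$. Put
$\|u-u'\|_{\partial\Delta}=\area(\partial\Delta\cap\{u\ne u'\})$.

\begin{lemma}\label{lip}
Let $u,u'$ be polyhedral and transversal to $\Delta$. As $L\to\infty$ with
$\ell$ fixed,
\[
|\cE(\Delta_L,u_L)-\cE(\Delta_L,u'_L)|
\le\big(C\|u-u'\|_{\partial\Delta}+o(1)\big)L^{d-1}.
\]
The bound holds for $\psi$ and for $\log Z$ separately. If $u=u'=a$ outside a
bounded set, it also holds for
$\log Z(H^{u_L}_{\Lambda'_L\setminus\Delta_L}+U(u_L,\Delta_L))$.
\end{lemma}

\begin{proof}
For $\psi$ use \eqref{g}. For $\log Z$, let $D$ be the domain and $\nu$ the
Gibbs state for $u$. Let $Y$ be the set of sites of $D$ that are within
distance $3w$ of the boundary of $\Delta_L$ and at which $u_L\ne u'_L$. Put
$Y_b=Y\cap\{u'_L=b\}$. By transversality,
$\sum_b|\partial Y_b|\le(C\|u-u'\|_{\partial\Delta}+o(1))L^{d-1}$, with $C$
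independent of $\ell$.

As a trial state for $u'$ take $\nu$ outside $Y$ and $\omega_b$ on each $Y_b$.
Ignore the penalties for a moment. The old free energy in $Y$ is at least
$-p|Y|-C|\partial Y|$, by \eqref{stab}. The new one is at most
$-p|Y|+C\sum_b|\partial Y_b|$. Now consider the penalties. Apart from
$o(L^{d-1})$ terms near the jumps of $u$ and $u'$, each new one either is
unchanged or depends only on the sites of one $Y_b$. In the second case its
expectation is at most $we^{-\ell}$, by \eqref{pi}, and there are at most $|Y|$
such terms. Since $w^2e^{-\ell}\le C$, this gives one of the two inequalities.
The other follows by symmetry.
\end{proof}

\begin{prop}\label{tension}
There are a sequence of values $\ell\to\infty$ and continuous functions
$\tau_{bc}$ such that, for every cube $\Delta$ and every flat profile $\bar u$
transversal to it,
\[
\lim_{\ell\to\infty}\limsup_{L\to\infty}
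\big|L^{1-d}\cE(\Delta_L,\bar u_L)-W(\bar u;\Delta)\big|=0 .
\]
\end{prop}

\begin{proof}
Constant profiles are covered by \eqref{pure}. Fix $b\ne c$ and a unit vector
$n$. Let $v_t(x)=b$ if $x\cdot n<t$, and $v_t(x)=c$ otherwise. With
$\Delta(R)=\{1,\dots,R-2\}^d$ put
\[
f_R(s)=R^{1-d}\cE(\Delta(R),v_{Rs}),\qquad
\tau_{\ell,R}=\int_{-2d}^{2d}f_R(s)\,ds,\qquad
\tau_\ell=\liminf_{R\to\infty}\tau_{\ell,R}.
\]
By \eqref{stab} and \eqref{g}, $|f_R|\le C_\ell$. Let $h(s)$ be the area of the
section $\{y\cdot n=s\}$ of the unit cube, so that $\int h=1$. We claim that,
for transversal $s$ and large $R$,
\begin{equation}\label{sub}
\limsup_{L\to\infty}f_L(s)\le\tau_{\ell,R}\,h(s)+\eps_\ell+C_\ell/R .
\end{equation}

Let $n_i$ be a component of $n$ of largest modulus. Take
$t\in[Ls,Ls+|n_i|]$ and $\xi\in\{0,\dots,R-1\}^d$. Consider the cells
$x+\Delta(R)$ with $x\in\xi+R\bZ^d$ and $|t-x\cdot n|\le2dR$. Let $D'$ consist
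of the cells contained in $\Delta(L)$, and of the sites of $\Delta(L)$ at
distance at least 3 from all cells. This set is simple. The latter sites form
two parts, one on each side of the hyperplane, to which \eqref{pure} applies.
In Lemma~\ref{glue} with $D=\Delta(L)$ we have $|E|\le(C+o(1))L^{d-1}$, and the
mean of $|E^*|$ over $\xi$ is at most $(Cw/R+o(1))L^{d-1}$. Averaging over
$\xi$ gives
\[
\cE(\Delta(L),v_t)\le R^{-d}\sum_x\cE(\Delta(R),v_{t-x\cdot n})
+\big(\eps_\ell+C_\ell/R+o(1)\big)L^{d-1}.
\]
The sum is over all $x$ with $|t-x\cdot n|\le2dR$ and
$x+\Delta(R)\subset\Delta(L)$. Now average over $t$. Each lattice line in the
direction $i$ that crosses the band inside $\Delta(L)$ contributes
$\tau_{\ell,R}/|n_i|$. There are $(|n_i|h(s)+o(1))L^{d-1}$ such lines, and the
other lines contribute $o(L^{d-1})$. By Lemma~\ref{lip}, the left side is
$(f_L(s)+o(1))L^{d-1}$. This proves \eqref{sub}.

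It follows that $\limsup_Lf_L(s)\le\tau_\ell h(s)+\eps_\ell$. On the other hand
$\liminf_L\int f_L=\tau_\ell\int h$, by definition. Fix a transversal $s_0$ and
$\zeta>0$. In the integral, bound $f_L(s)$ by the upper bound just proved when
$|s-s_0|>\zeta$, and compare it with $f_L(s_0)$ by Lemma~\ref{lip} otherwise.
Fatou's lemma yields
\[
\liminf_Lf_L(s_0)\ge\frac{\tau_\ell}{2\zeta}\int_{s_0-\zeta}^{s_0+\zeta}h
-o_\zeta(1)-\eps_\ell/\zeta ,
\]
where $o_\zeta(1)\to0$ as $\zeta\to0$, uniformly in $\ell$. The numbers
$\tau_\ell$ are bounded, by Lemma~\ref{lip} and \eqref{pure}. Therefore
$\limsup_L|f_L(s_0)-\tau_\ell h(s_0)|\to0$ as $\ell\to\infty$.

Choose a sequence of values of $\ell$ along which $\tau_\ell$ converges for all
$b,c$ and for a countable dense set of directions. Apply Lemma~\ref{lip} to
hyperplanes through the center of the cube. It shows that $\tau_\ell$ converges
in every direction, that the limit $\tau_{bc}(n)$ is continuous, and that
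$\tau_{bc}(n)=\tau_{cb}(-n)$. General cubes follow by translation and scaling.
\end{proof}

From now on $\ell$ runs through this sequence.

\subsection{The free energy of a profile}

Let $\Delta_r(x)=x+(0,r)^d$.

\begin{lemma}\label{gmt}
Let $u\in\cP_a$. For each $r$ there are flat profiles $\bar u_x$, measurable in
$x$ and transversal to $\Delta_r(x)$ for almost every $x$, such that the
function
\[
e_r(x)=\|u-\bar u_x\|_{\partial\Delta_r(x)}
+|W(u;\Delta_r(x))-W(\bar u_x;\Delta_r(x))|
\]
satisfies $r^{-d}\int e_r(x)\,dx\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
We use standard facts on sets of finite perimeter \cite{AFP}. Let $\mu$ be the
restriction of $\area$ to $J_u$. For almost every $x$, the restriction of $u$
to $\partial\Delta_r(x)$ is its inner trace. If $\mu(\Delta_r(x))=0$, let
$\bar u_x$ be the constant value of $u$ in the cube. Otherwise choose it in a
countable dense family of flat profiles, so that it minimizes the first term of
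$e_r(x)$ up to an error $r\mu(\Delta_r(x))$.

By the trace and Poincar\'e inequalities, some constant profile makes that term
at most $C\mu(\Delta_r(x))$. The area of a section of a cube is at most that of
either part of the boundary. It follows that $e_r(x)\le C\mu(\Delta_r(x))$.
Write
\[
r^{-d}\int e_r(x)\,dx=\int\mu(dy)\int_{(0,1)^d}
\frac{e_r(y-rz)}{\mu(\Delta_r(y-rz))}\,dz .
\]
For $\mu$-almost every $y$, the blow-ups of $u$ at $y$ converge in
$L^1_{\rm loc}$ to a flat profile, and those of $\mu$ converge to the area
measure of its hyperplane. Also, $y$ is a Lebesgue point of the density of
$W(u;\cdot)$ with respect to $\mu$. The hyperplane passes through the interior
of the rescaled cube. So the convergence in this cube is strict, and the traces
converge. The rescaled profiles $\bar u_{y-rz}$ must then converge to the same
flat profile. Since $\tau$ is continuous, the integrand tends to zero. It is
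bounded, so dominated convergence applies.
\end{proof}

Given $r>0$, an integer $k$ and $\xi\in[0,r)^d$, divide the cube
$\Omega=\xi+[-kr,kr]^d$ into cubes $\Delta^j$ of side $r$. On the lattice let
$E$ be the corresponding grid of walls of thickness 2, including the outer
wall, and let $\Delta^j_L$ be its cells. For a polyhedral $u'$ that equals $a$
outside a bounded set, put
\begin{equation}
U=U(u'_L,E),\qquad\cF_L=L^{1-d}\log\frac{Z(H_L)}{Z(H_L+U)}\ge0 .
\end{equation}

\begin{prop}\label{grid}
Let $u\in\cP_a$ and $\eta>0$. Choose $r$ small, then $k$ large, and then $\ell$
large and $|\{u'\ne u\}|$ small. Then
\[
r^{-d}\int_{[0,r)^d}\limsup_{L\to\infty}|\cF_L-W(u)|\,d\xi\le\eta .
\]
\end{prop}

\begin{proof}
For almost every $\xi$, $u'$ is transversal to all the cubes. We first show
that
\begin{equation}\label{cells}
\limsup_L\Big|\cF_L-L^{1-d}\sum_j\cE(\Delta^j_L,u'_L)\Big|
\le C\|u'-a\|_{\partial\Omega}+\eps_\ell ,
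\end{equation}
where $\eps_\ell$ may depend on $r$ and $k$, but not on $u'$ or $\xi$. By
\eqref{bog} and \eqref{pi} we may replace $Z(H_L)$ by $Z(H_L+U(a,E))$.

Freeze the outer wall in both partition functions, to $a$ and to $u'_L$
respectively. Start with a connected piece of diameter $2\ell+1$, at a cost
$C_\ell$, and then add adjacent sites $x$ one at a time. If $u'_L=a$ on
$B_{3w}(x)$, the two logarithms change by the same amount up to $e^{-\ell}$, by
Proposition~\ref{screen}. If $u'_L$ is another constant on that ball, each
changes by at most $C$, by \eqref{onesite}. Only $o(L^{d-1})$ sites remain.

Both partition functions now factorize. The exterior factors are compared by
Lemma~\ref{lip}. The interior factors are evaluated by Lemma~\ref{glue}, and
their terms $\psi$ are compared by Lemma~\ref{lip}. Applying \eqref{pure} to
the cells with constant label $a$, we obtain \eqref{cells}.

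Let $\bar u^j$ be the flat profile that Lemma~\ref{gmt} assigns to $\Delta^j$.
By \eqref{cells}, Lemma~\ref{lip} and Proposition~\ref{tension},
\[
\limsup_L\Big|\cF_L-\sum_jW(\bar u^j;\Delta^j)\Big|
\le C\sum_j\|u'-\bar u^j\|_{\partial\Delta^j}
+C\|u'-a\|_{\partial\Omega}+\eps_\ell(\xi).
\]
Here $\eps_\ell(\xi)$ is bounded, does not depend on $u'$, and tends to zero.
Average over $\xi$. Replacing $u'$ by $u$ on the right costs at most
$C|\{u\ne u'\}|/r$. The averages of $\|u-a\|_{\partial\Omega}$ are summable
over $k$, with sum at most $C|\{u\ne a\}|/r$, so they tend to zero. Finally
$W(u;\Omega)\to W(u)$ as $k\to\infty$, and Lemma~\ref{gmt} completes the proof.
\end{proof}

We next describe the states whose relative entropy is of surface order. Let
$\ell_L=\lceil\log^2L\rceil$ and $\sigma^*=\sigma^{\ell_L}$. Let $m^*_L(y)$ be
the vector of the indicators $\one(\sigma^*_{\lfloor Ly\rfloor}=b)$, and put
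$T^*=T_{\ell_L}(B_{L^2}(0))$. This bounds the number of excited plaquettes of
$\sigma^*$ in $B_{L^2}(0)$. By \eqref{tight},
\begin{equation}\label{tstar}
\nu_L(T^*)\le S(\nu_L|\rho_L)+o(1).
\end{equation}

\begin{lemma}\label{comp}
Suppose that $S(\nu_L|\rho_L)=O(L^{d-1})$, possibly along a subsequence.
\begin{enumerate}
\item For each cube $\Delta$, the expected fraction of sites of $L\Delta$ with
$\sigma^\ell\ne\sigma^*$ is at most $Ce^{-\ell/2}+o(1)$.
\item $m_L-m^*_L\to0$ weakly, in probability.
\item If $m_L\to m$ in probability, then $m\in\cP_a$ and $m^*_L\to m$ in
$L^1_{\rm loc}$, in probability. Moreover
$c\,\area(J_m)\le\liminf L^{1-d}S(\nu_L|\rho_L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. These sites lie in the hulls of contours with diameter between $\ell+2$ and
$\ell_L+1$. Their number is at most $\sum_nCn^dT_n(L\Delta)$, with $n$ in this
range. Now use \eqref{tight}.

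2. By \eqref{pi}, the local observable
$\chi^b(\sigma_0)-\one(\sigma^\ell_0=b)$ has mean at most $e^{-\ell}$ in
modulus in every pure phase. Apply Lemma~\ref{loceq} and part 1, and let
$\ell\to\infty$.

3. By \eqref{tstar} and part 2, we can select configurations with
$T^*\le2S(\nu_L|\rho_L)+1$ and $m^*_L\to m$ weakly. In the ball of radius $L$,
the total variation of $m_L^*$ is at most $CT^*/L^{d-1}$. The sites where
$\sigma^*\ne a$ lie in hulls of large contours. By the isoperimetric
inequality, their rescaled volume in this ball is at most
$C(T^*/L^{d-1})^{d/(d-1)}$. Compactness in $BV$ gives $m\in\cP_a$ and the bound
on $J_m$. Since $m$ is a vector of indicators, weak convergence of $m^*_L$ to
$m$ implies convergence in $L^1_{\rm loc}$.
\end{proof}

\begin{theorem}\label{gamma}
Let $u\in\cP_a$.
\begin{enumerate}
\item If $m_L\to u$ in $\nu_L$-probability along a subsequence, then along it
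$\liminf L^{1-d}S(\nu_L|\rho_L)\ge W(u)$.
\item For every neighborhood $\mathcal V$ of $u$ in $\cX$ and every
$\eta\in(0,1)$, there are states $\nu_L$ with
$\limsup L^{1-d}S(\nu_L|\rho_L)\le W(u)+\eta$ and
$\liminf\nu_L(m_L\in\mathcal V)\ge1-\eta$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. We may assume that $S(\nu_L|\rho_L)=O(L^{d-1})$. Fix $\eta>0$, and take $r$
and $k$ as in Proposition~\ref{grid}. By \eqref{var}, for every $\xi$,
\[
L^{1-d}S(\nu_L|\rho_L)\ge\cF_L-\beta L^{1-d}\nu_L(U).
\]
Average over $\xi$. By Fatou's lemma, the first term contributes at least
$W(u)-\eta$ in the limit. A given site is penalized for a fraction at most
$Cw/(rL)$ of the values of $\xi$. So, by \eqref{pi} and Lemma~\ref{comp}, the
average of the second term is asymptotically at most
\[
C(r,k)\,w^2\big(e^{-\ell/2}+|\{u\ne u'\}|\big).
\]
This is less than $\eta$ if we take $\ell$ large and then $u'$ close to $u$.

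2. Sampling $u$ on a fine grid with a random shift gives polyhedral profiles
$u'$ that equal $a$ outside a bounded set, are arbitrarily close to $u$, and
satisfy $\area(J_{u'})\le C\area(J_u)$. Use such a $u'$ in
Proposition~\ref{grid}, and choose $\xi$ so that $u'$ is transversal and
$\limsup\cF_L\le W(u)+\eta$. The state $\nu_L=\rho_{H_L+U}$ satisfies
\begin{equation}\label{trial}
S(\nu_L|\rho_L)+\beta\nu_L(U)=L^{d-1}\cF_L .
\end{equation}
It remains to locate its profile. Below, $C_u$ may depend on $u$ but not on $r$
or $k$.

If $\pi^b_y=0$ for all $y\in B_{5\ell}(x)$, then $\sigma^\ell_x=b$. Indeed, all
contours meeting the interior of this ball are small, so $\sigma^\ell$ has a
constant label there. Follow a ray from $x$, going around each small hull along
its exterior boundary. This gives a connected set of plaquettes in the ball, of
diameter greater than $\ell$, which have that label in $\sigma$. The label must
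therefore be $b$.

Let $E_1$ consist of one layer from each wall orthogonal to the first axis. If
$x\in E_1$ and $\sigma^*_x\ne u'_L(x)$, one of three things happens.
\begin{itemize}
\item The field $u'_L$ is not constant on $B_{3w}(x)$. There are $o(L^{d-1})$
such sites.
\item A penalty is paid in $B_{5\ell}(x)$. The expected number of such sites is
at most $C\ell^d\nu_L(U)/w$.
\item $\sigma^\ell_x\ne\sigma^*_x$. Then $x$ is in the hull of a large contour
$\gamma$ of diameter at most $\ell_L+1$. This hull meets only one layer of
$E_1$, and it does so in at most $|\gamma|$ points, as one sees by projecting
along the first axis. So there are at most $T_\ell(E_1)$ such sites.
\end{itemize}
By \eqref{tight} and \eqref{trial}, the expected total is at most $C_uL^{d-1}$
when $\ell$ is large.

Every site enclosed by the outer wall is joined to $E_1$ by a segment of length
at most $rL$, parallel to the first axis. Suppose that $\sigma^*\ne u'_L$ at
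this site. Then either the same is true at the endpoint, or the segment meets
an excited plaquette of $\sigma^*$ or of $u'_L$. By \eqref{tstar} and the bound
on $J_{u'}$, the expected number of these plaquettes is at most $C_uL^{d-1}$.
Hence the expected volume of $\Omega\cap\{m^*_L\ne u'\}$ is at most
$C_ur+o(1)$. Markov's inequality and part 2 of Lemma~\ref{comp} finish the
proof, if $r$ is small, $k$ is large and $u'$ is close to $u$.
\end{proof}

\begin{proof}[Proof of items 2 and 3 of Theorem~\ref{main}]
Let $I^-(m)\le I^+(m)$ be the lower and upper local rates of $m_L$ at
$m\in\cX$. For $u\in\cP_a$, part 2 of Theorem~\ref{gamma} and \eqref{mono} give
$I^+(u)\le W(u)$.

Conversely, suppose that $I^-(m)<\infty$. The point $m$ has a base of
neighborhoods, each defined by finitely many inequalities on averages of the
$\chi^b$ over cubes. Apply Lemma~\ref{cond} to the projections onto these
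neighborhoods, and choose a diagonal sequence. We obtain states $\nu_L$, along
a subsequence, such that $m_L\to m$ in probability and
$\limsup L^{1-d}S(\nu_L|\rho_L)\le I^-(m)$. By Lemma~\ref{comp}, $m\in\cP_a$
and $c\,\area(J_m)\le I^-(m)$. By part 1 of Theorem~\ref{gamma},
$W(m)\le I^-(m)$. Thus $I^\pm=W$ on $\cP_a$ and $I^\pm=\infty$ elsewhere. As
$\cX$ is compact, this proves item 2.

For item 3 let $A'=\sum_b\omega_b(A)\chi^b(\sigma_0)$. Its average over
$\{0,\dots,L-1\}^d$ is $\int_{[0,1]^d}\sum_b\omega_b(A)m^b_L$, a continuous
function of $m_L$. By item 2 and the contraction principle, it satisfies the
large deviation principle with rate function $I$. Since
$\omega_b(A')=\omega_b(A)$ for all $b$, Proposition~\ref{transfer} gives the
same principle for $L^{-d}K_L$.
\end{proof}

\end{document}
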